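\documentclass[11pt,reqno]{article}
\usepackage{geometry,amsmath,amsthm,amssymb,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{question}[thm]{Question}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\vol}{\operatorname{vol}}

\begin{document}
\title{A random double cover of a congruence hyperbolic $d$-manifold has relative spectral gap $\frac{(d-1)^2}{4}-\varepsilon$}
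\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $X$ be a closed arithmetic hyperbolic manifold of simplest type, of any dimension $d\ge2$, and let $X'$ be a principal congruence cover of $X$ of degree $N$. We prove that for any $\eps>0$, with probability tending to $1$ as $N\to\infty$, a uniformly random double cover of $X'$ has no new eigenvalues below $\frac{(d-1)^2}{4}-\eps$. The constant is optimal, and the same holds for random $(\Z/2)^k$-covers with $k$ up to a power of $N$. Hence in every dimension there are closed hyperbolic manifolds of arbitrarily large volume $V$ with at most $(\log V)^{C}$ eigenvalues below $\frac{(d-1)^2}{4}-\eps$. We prove corresponding results for all closed Riemannian manifolds with non-amenable virtually special fundamental group, and for permutation representations of such groups. In the last setting we show that a power of the logarithm cannot be avoided.
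\end{abstract}

\tableofcontents

\section{Introduction}\label{sec:intro}

The spectral gap of a large compact space is limited by the spectrum of its universal cover. In many settings a random construction attains this limit.

The model case is that of regular graphs. Friedman \cite{Friedman} proved that a random regular graph has an almost optimal spectral gap, and Bordenave and Collins \cite{BC} proved the same for the new eigenvalues of a random cover of large degree of a fixed graph. One can also fix the degree of the cover and let the base grow, as proposed by Bilu and Linial \cite{BL}. Mohanty, O'Donnell and Paredes \cite{MOP} showed that the new eigenvalues of a random double cover are almost optimal when the short cycles of the base are far apart.

For closed hyperbolic surfaces, Magee, Naud and Puder \cite{MNP} proved that a random cover of large degree has no new eigenvalues below $\frac3{16}-\eps$, and conjectured that $\frac3{16}$ can be replaced by $\frac14$. Their conjecture is now a theorem of Magee, Puder and van Handel \cite{MPvH}, following work of Hide and Magee \cite{HM} on surfaces with cusps.

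\emph{This paper is about the same problem in arbitrary dimension.}

Let $X=\Gamma\backslash\HH^d$ be a closed hyperbolic manifold, and write $0=\lambda_0(X)<\lambda_1(X)\le\cdots$ for the eigenvalues of its Laplacian. The spectrum of $\HH^d$ is $[\frac{(d-1)^2}{4},\infty)$. If $Y\to X$ is a finite cover, its \emph{new} eigenvalues are those of the Laplacian on the orthogonal complement of the functions pulled back from $X$.

\begin{question}\label{q:main}
Given $\eps>0$, does $X$ have covers of arbitrarily large degree with no new eigenvalues below $\frac{(d-1)^2}{4}-\eps$?
\end{question}

When $d\ge4$ there is an obstacle that does not exist for surfaces. A totally geodesic hypersurface with many lifts produces many eigenvalues below $d-2+\eps$ (Proposition \ref{prop:barrier}), and $d-2<\frac{(d-1)^2}{4}$. This defeats the random covers obtained by cutting along disjoint totally geodesic hypersurfaces and regluing with random permutations. It also defeats principal congruence covers. Indeed, the direct analog of Selberg's eigenvalue conjecture is false in these dimensions, by work of Burger, Li and Sarnak \cite{BLS}.

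We show that the constant $\frac{(d-1)^2}{4}$ is nevertheless attained in every dimension, if either the base is allowed to grow or polylogarithmically many exceptions are allowed.

Let $K$ be a totally real number field with ring of integers $\OO$. Let $Q$ be a quadratic form over $\OO$ that has signature $(d,1)$ at one real place and is definite at the others. Let $\Gamma$ be a torsion-free subgroup of finite index in $\mathrm{O}(Q,\OO)$ that preserves the hyperboloid sheet $\HH^d$. Then $X=\Gamma\backslash\HH^d$ is called \emph{arithmetic of simplest type}. It is closed whenever $K\ne\mathbf{Q}$, so closed examples exist for all $d$. For a non-zero ideal $\fa\subset\OO$, let $\Gamma(\fa)\le\Gamma$ be the kernel of reduction modulo $\fa$, and let $X_\fa=\Gamma(\fa)\backslash\HH^d$. Every
\[
\phi\in\Hom\big(\Gamma(\fa),(\Z/2)^k\big)
\]
defines a cover $X_{\fa,\phi}=\Gamma(\fa)\backslash(\HH^d\times(\Z/2)^k)$ of $X_\fa$ of degree $2^k$. We choose $\phi$ uniformly at random. For $k=1$ this is a uniformly random double cover. Our main theorem is the following.

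\begin{thm}\label{thm:main}
Let $X$ be a closed arithmetic hyperbolic manifold of simplest type and dimension $d\ge2$. There is $C=C(X)$ such that the following holds whenever $N=[\Gamma:\Gamma(\fa)]\ge C$ and $k\ge1$. With probability at least $1-\frac1N$, every new eigenvalue of $X_{\fa,\phi}\to X_\fa$ is at least
\[
\frac{(d-1)^2}{4}-C\left(\frac{\log(k+\log N)}{\log N}\right)^2 .
\]
In particular, for each $\eps>0$ there is $c>0$ such that if $k\le N^c$, then with probability tending to $1$ as $N\to\infty$ there are no new eigenvalues below $\frac{(d-1)^2}{4}-\eps$.
\end{thm}

\begin{rem}
The constant is optimal. The manifolds $X_\fa$ contain embedded balls of radius tending to infinity. Placing the first Dirichlet eigenfunction of such a ball on two of its lifts, with opposite signs, shows that there is always a new eigenvalue at most $\frac{(d-1)^2}{4}+o(1)$.
\end{rem}

In Theorem \ref{thm:main} the degree of the random cover can be exponential in a power of $N$. The old eigenvalues are then very few compared with the volume. This consequence needs neither arithmeticity nor constant curvature. Call a finitely generated group \emph{virtually special} if it has a subgroup of finite index that embeds in a finitely generated right-angled Artin group. Examples are the fundamental groups of closed hyperbolic manifolds of dimension $2$ or $3$ \cite{Agol}, those of the manifolds in Theorem \ref{thm:main} \cite{BHW}, and products of these.

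\begin{thm}\label{thm:polylog}
Let $X$ be a closed connected Riemannian manifold whose fundamental group is virtually special and not amenable, and let $\tilde X$ be its universal cover. For all $\eps,\Lambda>0$ there is $C>0$, and there are connected covers $X''\to X'\to X$ with $n=\deg(X''\to X)$ arbitrarily large, such that:
\begin{enumerate}
\item $\deg(X'\to X)\le(\log n)^C$;
\item for every $p$, each new eigenvalue in $[0,\Lambda]$ of the Hodge Laplacian on $p$-forms for $X''\to X'$ lies within $\eps$ of the $L^2$-spectrum on $p$-forms of $\tilde X$;
\item the Laplacian on functions of $X''$ has at most $(\log n)^C$ eigenvalues below $\lambda_0(\tilde X)-\eps$, where $\lambda_0(\tilde X)$ is the bottom of the spectrum of $\tilde X$.
\end{enumerate}
\end{thm}

\begin{cor}\label{cor:extremal}
Let $d\ge2$. Let $k(V)$ be an integer-valued function that is $o(V)$ and grows faster than every power of $\log V$. Then, as $X$ ranges over closed hyperbolic $d$-manifolds,
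\[
\limsup_{\vol(X)\to\infty}\lambda_{k(\vol(X))}(X)=\frac{(d-1)^2}{4}.
\]
\end{cor}

\begin{rem}
We do not answer Question \ref{q:main}, and we do not prove that $\lambda_1$ can approach $\frac{(d-1)^2}{4}$. For $d\ge4$ the manifolds $X_{\fa,\phi}$ do have unboundedly many eigenvalues below $d-2+\eps$, inherited from $X_\fa$. See Remark \ref{rem:congruence}.
\end{rem}

There is a version of these results for groups. Let $\lambda_\Gamma$ denote the regular representation of $\Gamma$. Unitary representations $\sigma_j$ of $\Gamma$ \emph{converge strongly} if $\|\sigma_j(z)\|\to\|\lambda_\Gamma(z)\|$ for all $z\in\C[\Gamma]$.

\begin{thm}\label{thm:strong}
Let $\Gamma$ be virtually special.
\begin{enumerate}
\item $\Gamma$ has a strongly convergent sequence of representations by signed permutation matrices.
\item Suppose that $\Gamma$ is not amenable. For each finite set $\mathcal Z\subset\C[\Gamma]$ and each $\eps>0$ there is $C>0$ with the following property. There are transitive actions of $\Gamma$ on $n$ points, with $n$ arbitrarily large, such that $\C^n$ has an invariant subspace of codimension at most $(\log n)^C$ on which every $z\in\mathcal Z$ has norm at most $\|\lambda_\Gamma(z)\|+\eps$.
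\end{enumerate}
\end{thm}

Magee \cite{MageeSurvey} observed that the codimension in part 2 cannot be $1$ for a product of three non-abelian free groups. We make his argument quantitative, and find that part 2 is sharp up to the value of $C$.

\begin{thm}\label{thm:sharp}
Let $\Gamma$ be the product of three free groups of rank two. There are $\mathcal Z$, $\eps$ and $c>0$ such that, for every transitive action of $\Gamma$ on $n$ points, any invariant subspace satisfying the norm bounds of Theorem \ref{thm:strong}(2) has codimension at least $c(\log n)^{1/3}$.
\end{thm}

Theorems \ref{thm:main}, \ref{thm:polylog} and \ref{thm:strong} all come from one inequality. Suppose that a finitely generated group $\Gamma$ acts on a CAT(0) cube complex $\CC$ of finite dimension $D$, and that the action on vertices is free. Fix a vertex $o$. For an integer $\ell\ge1$ let
\[
B_\ell=\{\gamma\in\Gamma: d_\CC(o,\gamma o)\le\ell\},
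\]
where $d_\CC$ is the distance in the $1$-skeleton. Let $\W_\ell$ be the set of hyperplanes that separate $o$ from some vertex at distance at most $\ell$. We call a normal subgroup $\Gamma'\le\Gamma$ of finite index \emph{$\ell$-separating} if no two distinct members of $\W_\ell$ lie in the same $\Gamma'$-orbit.

\begin{thm}\label{thm:moment}
Let $\Gamma'$ be $\ell$-separating, and let $\Gamma''$ be the intersection of the kernels of all homomorphisms $\Gamma'\to\{\pm1\}$. For every $m\ge1$ and all $f_1,\dots,f_m:B_\ell\to[0,\infty)$ of finite support,
\[
\sum_{\substack{\gamma_1,\dots,\gamma_m\in B_\ell\\ \gamma_1\cdots\gamma_m\in\Gamma''}}f_1(\gamma_1)\cdots f_m(\gamma_m)\ \le\ (m\ell+1)^{2Dm}\prod_{i=1}^m\|f_i\|_2 .
\]
\end{thm}

\subsection{Related works}

\paragraph*{Surfaces.}
Hide, Macera and Thomas \cite{HMT} obtained a polynomial rate in the theorem of \cite{MPvH}. Hide, Moy and Naud \cite{HMN} treated variable negative curvature, and Anantharaman and Monk \cite{AM} the Weil--Petersson model. See \cite{MN} for a recent survey. Hatcher and Petri \cite{HP} found surfaces all of whose double covers have a new eigenvalue close to $0$. So a statement like Theorem \ref{thm:main} needs some hypothesis on the base.

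\paragraph*{Congruence manifolds.}
Bergeron and Clozel \cite{BeCl} used Arthur's classification to constrain the eigenvalues of congruence hyperbolic manifolds below $\frac{(d-1)^2}{4}$. Density theorems in the style of Sarnak and Xue \cite{SX} bound the number of eigenvalues below $\frac{(d-1)^2}{4}-\eps$ by a power of the volume. For $d\ge4$ we know of no earlier sequence of non-trivial covers of closed hyperbolic $d$-manifolds, with volume tending to infinity, whose least new eigenvalue was proved to approach $\frac{(d-1)^2}{4}$.

\paragraph*{Strong convergence.}
Strongly convergent finite-dimensional unitary representations were found for free groups by Haagerup and Thorbj\o rnsen \cite{HT}, and for virtually special groups by Magee and Thomas \cite{MT}. Gao, Kunnawalkam Elayavalli, Manzoor and Patchell \cite{GKMP} showed that the images can be taken to be finite. These results give flat vector bundles with almost optimal spectral gap. They do not control the new spectrum of a cover, for which a whole permutation representation must be handled. Our proof of Theorem \ref{thm:strong}(1) is independent of these works and uses no results from random matrix theory. For free groups, random signings were already used in this way by O'Donnell and Wu \cite{OW}.

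\paragraph*{Sources of the method.}
We use the trace method, as in Broder--Shamir \cite{BS} and \cite{MNP}. Counting walks by distinguishing new steps from old ones goes back to F\"uredi and Koml\'os \cite{FK}, and is the basis of \cite{MOP}. Passing from one random character to a very large abelian cover by a union bound was done for graphs in \cite{ACKM,JMOPT}. The use of totally geodesic hypersurfaces to produce cohomology in congruence covers is due to Millson \cite{Millson}. Theorem \ref{thm:moment} is modelled on Haagerup's inequality \cite{Haagerup} and its extension to cube complexes by Chatterji and Ruane \cite{CR}. We remove its polynomial loss by taking powers, as Louder and Magee \cite{LM} do with Haagerup's inequality. The partial order on hyperplanes in \S\ref{sec:cubes} is standard; see \cite{BCGNW}.

\subsection{Structure of the proofs}

The new spectrum of a $(\Z/2)^k$-cover is the union of the spectra of $2^k-1$ twisted Laplacians, and each twist is a uniformly random character $\chi:\Gamma'\to\{\pm1\}$. Averaging the $m$th moment of a twisted operator over $\chi$ leaves the sum in Theorem \ref{thm:moment}. We obtain a norm bound that loses a factor polynomial in $m\ell$ and fails with probability at most $[\Gamma:\Gamma']e^{-m}$. An unwanted eigenvalue can be amplified by a factor exponential in $\ell$. So $m$, and with it $k$, can be exponentially large in $\ell$. This is carried out in \S\ref{sec:deduction}.

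To prove Theorem \ref{thm:moment}, color each hyperplane by its $\Gamma'$-orbit. A path that represents an element of $\Gamma''$ crosses each color an even number of times. In a graph this means that the path retraces its own edges. In higher dimension it does not, since a path can cross one closed hypersurface at two unrelated places. Thus the steps of the path cannot be paired with copies of themselves.

We use a weaker fact. Every step of the path contains a vertex that has few possible positions given the past, and also few possible positions given the future. The reason is that a vertex is determined by at most $D$ hyperplanes, and nearby hyperplanes are determined by their colors. The Cauchy--Schwarz inequality then splits the sum into two factors, one of which we evaluate forwards in time and the other backwards. The geometry is in \S\ref{sec:cubes} and the summation is in \S\ref{sec:moment}. The lower bounds in \S\ref{sec:lower} are not needed for the other theorems.

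\subsection{Notation}

Eigenvalues are counted with multiplicity. We write $\|\cdot\|$ for the operator norm, $\|\cdot\|_{\HS}$ for the Hilbert--Schmidt norm, and $v_r$ for the volume of a ball of radius $r$ in $\HH^d$. The letters $c$ and $C$ denote positive constants that may change from line to line. They may depend on the fixed data of the statement being proved, but never on $\ell$, $m$, $k$ or $\fa$.

\section{The proofs of the spectral theorems given Theorem \ref{thm:moment}}\label{sec:deduction}

Besides Theorem \ref{thm:moment} we need a supply of separating subgroups. The next proposition is proved in \S\ref{sec:separating}.

\begin{prop}\label{prop:separating}
In each of the following cases $\Gamma$ acts on a finite-dimensional CAT(0) cube complex, freely on vertices, and with the stated property.
\begin{enumerate}
\item If $\Gamma$ is as in Theorem \ref{thm:main}, then $\Gamma(\fa)$ is $\ell$-separating whenever $1\le\ell\le c\log[\Gamma:\Gamma(\fa)]$.
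\item If $\Gamma$ is a finitely generated subgroup of a finitely generated right-angled Artin group, then for each $\ell\ge1$ it has an $\ell$-separating subgroup $\Gamma_\ell$ of index at most $e^{C\ell}$. Each non-identity element lies in only finitely many $\Gamma_\ell$.
\end{enumerate}
\end{prop}

\subsection{A tail bound for random characters}

Let $\Gamma'\le\Gamma$ be $\ell$-separating of index $N$, and let $\chi\in\Hom(\Gamma',\{\pm1\})$ be uniformly random. Let $\pi_\chi=\Ind_{\Gamma'}^\Gamma\chi$. This is the action of $\Gamma$ by right translation on the functions $U:\Gamma\to\C$ with $U(g\gamma)=\chi(g)U(\gamma)$ for $g\in\Gamma'$. It is a representation by signed permutation matrices of size $N$.

\begin{lem}\label{lem:tail}
Let $(T_\gamma)_{\gamma\in B_\ell}$ be Hilbert--Schmidt operators on a Hilbert space, only finitely many of them non-zero. For every even $m\ge2$, with probability at least $1-Ne^{-m}$,
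\[
\Big\|\sum_\gamma T_\gamma\otimes\pi_\chi(\gamma)\Big\|\le e\,(m\ell+1)^{2D}\Big(\sum_\gamma\|T_\gamma\|_\HS^2\Big)^{1/2}.
\]
\end{lem}

\begin{proof}
The trace of $\pi_\chi(\gamma)$ is $0$ if $\gamma\notin\Gamma'$. Otherwise it is the sum of $\chi(u\gamma u^{-1})$ over coset representatives $u$. The subgroup $\Gamma''$ is characteristic in $\Gamma'$, hence normal in $\Gamma$. By orthogonality of characters,
\[
\E[\tr\pi_\chi(\gamma)]=N\cdot\mathbf 1\{\gamma\in\Gamma''\}.
\]
Let $A=\sum T_\gamma\otimes\pi_\chi(\gamma)$. Since $B_\ell$ is closed under inversion,
\[
\E\|A\|^m\le\E\tr\big((A^*A)^{m/2}\big)
=N\sum_{\gamma_1\cdots\gamma_m\in\Gamma''}\tr\big(T_{\gamma_1^{-1}}^*T_{\gamma_2}\cdots T_{\gamma_{m-1}^{-1}}^*T_{\gamma_m}\big).
\]
The absolute value of each trace on the right is at most the product of the Hilbert--Schmidt norms of its factors. Theorem \ref{thm:moment} gives
\[
\E\|A\|^m\le N(m\ell+1)^{2Dm}\Big(\sum_\gamma\|T_\gamma\|_\HS^2\Big)^{m/2},
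\]
and Markov's inequality finishes the proof.
\end{proof}

Now suppose that $\Gamma=\pi_1(X)$ for a closed Riemannian manifold $X$, and fix a bounded fundamental domain $F\subset\tilde X$. Let $T$ be a $\Gamma$-equivariant integral operator on $p$-forms of $\tilde X$. Suppose that its kernel $\kappa$ is bounded and has \emph{propagation at most $r$}, meaning that $\kappa(x,y)=0$ when $x$ and $y$ are more than $r$ apart. Put
\[
\|T\|_\Gamma=\|T\mathbf 1_F\|_\HS=\Big(\int_F\int_{\tilde X}\|\kappa(x,y)\|_\HS^2\,dx\,dy\Big)^{1/2}.
\]
The operator $T$ also acts on the forms $u$ that satisfy $g^*u=\chi(g)u$ for all $g\in\Gamma'$ and are square integrable modulo $\Gamma'$. We write $T_\chi$ for this action, and $\Delta_\chi$ for the Laplacian on the same space.

\begin{lem}\label{lem:kernel}
There is $c_0>0$, depending only on $X$ and the action on $\CC$, such that the following holds for large $\ell$. If $T$ has propagation at most $c_0\ell$ and $m\ge2$ is even, then with probability at least $1-Ne^{-m}$,
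\[
\|T_\chi\|\le e\,(m\ell+1)^{2D}\|T\|_\Gamma .
\]
\end{lem}

\begin{proof}
Identify a form $u$ with the function $U(\gamma)=(\gamma^*u)|_F$ from $\Gamma$ to the $L^2$ forms on $F$. By equivariance, $(TU)(\gamma)=\sum_\delta T_\delta U(\gamma\delta)$, where $T_\delta$ is given by the restriction of $\kappa$ to $F\times\delta F$. Hence
\[
T_\chi=\sum_\delta T_\delta\otimes\pi_\chi(\delta),\qquad\sum_\delta\|T_\delta\|_\HS^2=\|T\|_\Gamma^2 .
\]
If $T$ has propagation at most $r$ and $T_\delta\neq0$, then $\delta$ has word length at most $C(r+1)$ by the \v Svarc--Milnor lemma. So $d_\CC(o,\delta o)\le C(r+1)$, which is at most $\ell$ if $r\le c_0\ell$ with $c_0$ small and $\ell$ large. Now apply Lemma \ref{lem:tail}.
\end{proof}

Finally, let $\phi\in\Hom(\Gamma',(\Z/2)^k)$ be uniformly random. The regular representation of $(\Z/2)^k$ is the sum of its characters $\psi$. Therefore the new spectrum of the associated cover of $\Gamma'\backslash\tilde X$ is the union of the spectra of $\Delta_{\psi\circ\phi}$ over $\psi\ne1$. For each $\psi\neq1$, the character $\psi\circ\phi$ is uniformly distributed in $\Hom(\Gamma',\{\pm1\})$. So
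\begin{equation}\label{eq:union}
\parbox{0.85\textwidth}{the bound of Lemma \ref{lem:tail} or Lemma \ref{lem:kernel} holds for all $\chi=\psi\circ\phi$ with $\psi\ne1$ simultaneously, with probability at least $1-2^kNe^{-m}$.}
\end{equation}

\subsection{Proof of Theorem \ref{thm:main}}

Put $\rho=\frac{d-1}{2}$ and $\Gamma'=\Gamma(\fa)$. By Proposition \ref{prop:separating}, $\Gamma'$ is $\ell$-separating for $\ell=\lfloor c\log N\rfloor$. Let $r=c_0\ell$. We may assume that $N$ is large enough for Lemma \ref{lem:kernel} to apply and that $r\ge1$. Let $T$ be the operator on functions that integrates over balls of radius $r$. Then
\[
\|T\|_\Gamma=(\vol(X)\,v_r)^{1/2}.
\]

Suppose that $\Delta_\chi$ has an eigenfunction $u$ with eigenvalue $\rho^2-s^2$, where $0\le s\le\rho$. The mean of $u$ over the sphere of radius $t$ about $x$ is $\omega_s(t)u(x)$, where
\[
\omega_s(t)=\int_{S^{d-1}}(\cosh t-\theta_1\sinh t)^{s-\rho}\,d\theta
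\]
is the spherical function and $d\theta$ is the uniform probability measure. The base of the power is at most $e^t$ and the exponent is non-positive. Hence $\omega_s(t)\ge e^{(s-\rho)r}$ for $t\le r$. Since $v_r\ge ce^{2\rho r}$, we get
\begin{equation}\label{eq:amplify}
\|T_\chi\|\ge v_re^{(s-\rho)r}\ge c\,v_r^{1/2}e^{sr}.
\end{equation}

Let $m$ be the least even integer with $m\ge k+2\log N$. Then $2^kNe^{-m}\le\frac1N$. By \eqref{eq:union} and \eqref{eq:amplify}, with probability at least $1-\frac1N$, every new eigenvalue $\rho^2-s^2$ with $s\ge0$ satisfies
\[
e^{sr}\le C(m\ell+1)^{2D}\le C(k+\log N)^{4D}.
\]
As $r\ge c\log N$, this gives $s\le C\log(k+\log N)/\log N$, as required. \qed

\subsection{Proof of Theorem \ref{thm:polylog} and Corollary \ref{cor:extremal}}

\begin{proof}[Proof of Theorem \ref{thm:polylog}]
After replacing $X$ by a fixed finite cover, we may assume that Proposition \ref{prop:separating}(2) applies to $\Gamma=\pi_1(X)$. Let $\Gamma'=\Gamma_\ell$, of index $N\le e^{C\ell}$, and let $X'=\Gamma'\backslash\tilde X$. Since $\Gamma$ is not amenable, $\lambda_0(\tilde X)>0$ by Brooks' theorem \cite{Brooks}. We may assume that $\eps<\lambda_0(\tilde X)\le\Lambda$.

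Fix $p$. Let $\Sigma$ be the spectrum of the Laplacian on $p$-forms of $\tilde X$, and let $E$ be the set of points of $[0,\Lambda]$ at distance at least $\eps$ from $\Sigma$. There is a real even Schwartz function $h$, with Fourier transform supported in some interval $[-r_0,r_0]$, such that
\[
h(\sqrt\lambda)\ge1\quad(\lambda\in E),\qquad|h(\sqrt\lambda)|\le\tfrac12\quad(\lambda\in\Sigma).
\]
To find it, take an even function in $C_c^\infty(\mathbf R)$ that equals $\frac54$ on $\sqrt E$ and $0$ on $\sqrt\Sigma$, and approximate it uniformly within $\frac14$ by cutting off its Fourier transform smoothly. By finite propagation speed \cite{CGT}, the operator $S=h(\sqrt\Delta)$ on $\tilde X$ has a smooth kernel with propagation at most $r_0$, and $S_\chi=h(\sqrt{\Delta_\chi})$.

Let $j=\lfloor c_0\ell/r_0\rfloor$ and $T=S^j$. Since $\|S\|\le\frac12$, we have $\|T\|_\Gamma\le2^{1-j}\|S\|_\Gamma$. On the other hand, $\|T_\chi\|\ge1$ if $\Delta_\chi$ has an eigenvalue in $E$. Let $m$ be the largest even integer with $m\le e^{a\ell}$. If $a>0$ is small enough, then for all large $\ell$ and all $p$,
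\[
e\,(m\ell+1)^{2D}\,2^{1-j}\|S\|_\Gamma<1 .
\]

Take $k=m$ and let $X''$ be the random $(\Z/2)^k$-cover of $X'$. By \eqref{eq:union}, the probability that for some $p$ there is a new eigenvalue in the corresponding set $E$ is at most $(\dim X+1)(2/e)^mN$. This tends to $0$ as $\ell\to\infty$. Fix an outcome with no such eigenvalue. It satisfies assertion 2. For $p=0$ we have $0\in E$, so $X''$ is connected.

Its degree over $X$ is $n=2^mN$. Hence $\log n\ge ce^{a\ell}$, which gives assertion 1. By assertion 2, all eigenvalues of $X''$ on functions below $\lambda_0(\tilde X)-\eps$ come from $X'$. Neumann bracketing on the lift of a fixed triangulation of $X$ shows that $X'$ has at most $CN$ eigenvalues in $[0,\Lambda]$. This gives assertion 3.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:extremal}]
The lower bound follows from Theorem \ref{thm:polylog}(3), applied to a closed arithmetic manifold of simplest type. For the upper bound fix $r$. A closed hyperbolic $d$-manifold of volume $V$ contains at least $V/v_{2r}$ disjoint metric balls of radius $r$, and this exceeds $k(V)$ for large $V$. By Cheng's comparison theorem \cite{Cheng}, the first Dirichlet eigenvalue of each is at most that of a ball of radius $r$ in $\HH^d$. The latter tends to $\frac{(d-1)^2}{4}$ as $r\to\infty$. The min-max principle finishes the proof.
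\end{proof}

\subsection{Proof of Theorem \ref{thm:strong}}

Let $\Gamma_0\le\Gamma$ have finite index $t$ and embed in a right-angled Artin group. Let $\Gamma_\ell\le\Gamma_0$ be given by Proposition \ref{prop:separating}(2), and put $N=[\Gamma_0:\Gamma_\ell]$. For $\chi\in\Hom(\Gamma_\ell,\{\pm1\})$ let
\[
\pi_\chi=\Ind_{\Gamma_\ell}^{\Gamma_0}\chi,\qquad\sigma_\chi=\Ind_{\Gamma_\ell}^\Gamma\chi .
\]
Let $u,v$ range over representatives of $\Gamma_0\backslash\Gamma$. For $f\in\C[\Gamma]$ we have
\[
\sigma_\chi(f)=\sum_{\gamma\in\Gamma_0}T_\gamma\otimes\pi_\chi(\gamma),\qquad T_\gamma=\big(f(u^{-1}\gamma v)\big)_{u,v},\qquad\sum_\gamma\|T_\gamma\|_\HS^2=t\|f\|_2^2 .
\]

Fix $z\in\C[\Gamma]$ and take $f=(z^*z)^j$ with $j=\lfloor c\ell\rfloor$. If $c=c(z)$ is small and $\ell$ is large, then $T_\gamma=0$ outside $B_\ell$. Also $\|f\|_2\le\|\lambda_\Gamma(f)\|=\|\lambda_\Gamma(z)\|^{2j}$. By Lemma \ref{lem:tail}, with probability at least $1-Ne^{-m}$,
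\[
\|\sigma_\chi(z)\|\le\big(e\sqrt t\,(m\ell+1)^{2D}\big)^{1/(2j)}\|\lambda_\Gamma(z)\| .
\]
Let $m$ be the largest even integer with $m\le e^{a\ell}$. If $a=a(z,\eps)>0$ is small, then for all large $\ell$,
\begin{equation}\label{eq:strong}
\mathbb P\big[\|\sigma_\chi(z)\|>\|\lambda_\Gamma(z)\|+\eps\big]\le Ne^{-m}.
\end{equation}

\emph{Part 1.} Choose a random character $\chi_\ell$ for each $\ell$. The right side of \eqref{eq:strong} is summable in $\ell$. Apply the Borel--Cantelli lemma to rational $\eps$ and to the countably many $z$ with Gaussian rational coefficients. By approximation, almost surely $\limsup\|\sigma_{\chi_\ell}(z)\|\le\|\lambda_\Gamma(z)\|$ for all $z$.

For the reverse inequality let $\gamma\ne1$. For large $\ell$, none of the $t$ elements $u\gamma u^{-1}$ lies in $\Gamma_\ell$. As $\Gamma_\ell$ is normal in $\Gamma_0$, no conjugate of $\gamma$ lies in $\Gamma_\ell$, and so $\tr\sigma_{\chi_\ell}(\gamma)=0$. Thus the normalized traces converge to the canonical trace $\tau$ of $\C[\Gamma]$. It follows that $\liminf\|\sigma_{\chi_\ell}(z)\|\ge\tau((z^*z)^i)^{1/(2i)}$ for every $i$. The right side tends to $\|\lambda_\Gamma(z)\|$ as $i\to\infty$.

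\emph{Part 2.} Add to $\mathcal Z$ the average $z_0$ of a finite symmetric generating set. By non-amenability $\|\lambda_\Gamma(z_0)\|<1$, and we may assume $\|\lambda_\Gamma(z_0)\|+\eps<1$. Choose $a$ that works for all $z\in\mathcal Z$, and let $k=m$. By \eqref{eq:strong} and a union bound, for large $\ell$ there is $\phi:\Gamma_\ell\to(\Z/2)^k$ such that
\[
\|\sigma_{\psi\circ\phi}(z)\|\le\|\lambda_\Gamma(z)\|+\eps\qquad\text{for all $z\in\mathcal Z$ and all $\psi\neq1$.}
\]
Taking $z=z_0$ shows that none of these characters $\psi\circ\phi$ is trivial, so $\phi$ is surjective. The set $\Gamma/\ker\phi$ has $n=2^mtN$ points, and its permutation representation is $\bigoplus_\psi\sigma_{\psi\circ\phi}$. The summand with $\psi=1$ has dimension $tN\le(\log n)^C$. \qed

\section{Cube complexes}\label{sec:cubes}

\subsection{Hyperplanes and intervals}

Let $\CC$ be a CAT(0) cube complex of dimension $D$. Each hyperplane divides the vertices into two \emph{half-spaces}. Two hyperplanes \emph{cross} if all four intersections of their half-spaces are non-empty. Write $\W(x,y)$ for the set of hyperplanes that separate the vertices $x$ and $y$. We use three standard facts \cite{Sageev,SageevNotes}.
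\begin{itemize}
\item[(C1)] $|\W(x,y)|=d_\CC(x,y)$. In particular, $y$ is determined by $x$ and $\W(x,y)$.
\item[(C2)] A family of pairwise crossing hyperplanes has at most $D$ members.
\item[(C3)] Choose one half-space of each hyperplane. If the chosen half-spaces intersect pairwise, and all but finitely many contain a given vertex, then some vertex lies in all of them.
\end{itemize}

Fix a vertex $x$, and let $h^x$ be the half-space of $h$ that contains $x$. Define a partial order on all hyperplanes by
\[
h\le_xh'\iff h^x\subset h'^x .
\]
Each set $\W(x,y)$ is downward closed, since $y\notin h'^x$ and $h\le_xh'$ imply $y\notin h^x$. Let $M(x,y)$ be the set of its maximal elements. The \emph{interval} $I(x,y)$ is the set of vertices $v$ with $\W(x,v)\subset\W(x,y)$. For such $v$ we have $\W(y,v)=\W(x,y)\setminus\W(x,v)$.

\begin{lem}\label{lem:few}
For any vertex $x$ and any finite set $\mathcal S$ of hyperplanes, at most $(|\mathcal S|+1)^D$ vertices $v$ satisfy $M(x,v)\subset\mathcal S$. In particular, $|I(x,y)|\le(d_\CC(x,y)+1)^D$.
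\end{lem}

\begin{proof}
The set $\W(x,v)$ is finite and downward closed, so it is the downward closure of $M(x,v)$. By (C1), $v$ is therefore determined by $x$ and $M(x,v)$.

Let $h\ne h'$ belong to $M(x,v)$. Of the four intersections of their half-spaces, one contains $x$ and one contains $v$. The other two are non-empty because $h$ and $h'$ are incomparable. So $h$ and $h'$ cross, and $|M(x,v)|\le D$ by (C2). There are at most $(|\mathcal S|+1)^D$ subsets of $\mathcal S$ of size at most $D$. For the last statement take $\mathcal S=\W(x,y)$.
\end{proof}

\begin{lem}\label{lem:split}
Suppose that $\W(x,y)=\mathcal P\cup\mathcal F$. Then there is $v\in I(x,y)$ with
\[
M(x,v)\subset\mathcal P\qquad\text{and}\qquad M(y,v)\subset\mathcal F .
\]
\end{lem}

\begin{proof}
Let $\mathcal A\subset\W(x,y)$ be the downward closure of $\mathcal P$ under $\le_x$. For $h\in\mathcal A$ choose the half-space that contains $y$. For all other $h$ choose $h^x$.

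We check that the chosen half-spaces intersect pairwise. This is clear for two hyperplanes in $\mathcal A$, and for two outside $\mathcal A$. Suppose that $h\in\mathcal A$ and $h'\notin\mathcal A$ have disjoint chosen half-spaces. Then $h'^x\subset h^x$, so $h'\le_xh$ and $h'\in\mathcal A$, a contradiction.

By (C3) there is a vertex $v$ with $\W(x,v)=\mathcal A$. The maximal elements of $\mathcal A$ lie in $\mathcal P$. Moreover $M(y,v)\subset\W(x,y)\setminus\mathcal A\subset\mathcal F$.
\end{proof}

\subsection{Separating subgroups}\label{sec:separating}

In both cases of Proposition \ref{prop:separating}, hyperplanes are described by integral vectors, and small vectors stay distinct modulo a large ideal.

\begin{proof}[Proof of Proposition \ref{prop:separating}(1)]
We use the cubulation of Bergeron, Haglund and Wise \cite{BHW}. There are finitely many spacelike vectors $v_i\in\OO^{d+1}$ such that the $\Gamma$-translates of the hyperplanes $v_i^\perp\subset\HH^d$ form a locally finite family, and $\Gamma$ acts properly and cocompactly on the dual CAT(0) cube complex $\CC$. The hyperplanes of $\CC$ correspond equivariantly to the members of this family. We may assume that the $v_i^\perp$ lie in distinct $\Gamma$-orbits. Since $\Gamma$ is torsion-free, it acts freely on vertices.

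A member of $\W_\ell$ is dual to an edge within distance $\ell$ of $o$. By cocompactness and the \v Svarc--Milnor lemma, it has the form $(\gamma v_i)^\perp$ with $\gamma$ of word length at most $C\ell$. All Galois conjugates of the coordinates of $\gamma v_i$ then have absolute value at most $e^{C\ell}$.

Suppose that $g\in\Gamma(\fa)$ carries one such hyperplane $(\gamma v_i)^\perp$ to a different one $(\gamma'v_{i'})^\perp$. Then $i=i'$, and comparing values of $Q$ gives $g\gamma v_i=\pm\gamma'v_i$. So $\gamma v_i\mp\gamma'v_i$ is a non-zero vector with coordinates in $\fa$. Taking the norm of a non-zero coordinate gives $|\OO/\fa|\le e^{C\ell}$. Hence
\[
[\Gamma:\Gamma(\fa)]\le|\OO/\fa|^{(d+1)^2}\le e^{C\ell}.
\]
This is impossible if $\ell\le c\log[\Gamma:\Gamma(\fa)]$ with $c$ small.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:separating}(2)]
Every finitely generated right-angled Artin group embeds in a right-angled Coxeter group $W$ with a finite generating set $S$ \cite{DJ}. So we may assume that $\Gamma\le W$. We use the following facts from \cite{Davis}. The Davis complex of $W$ is a CAT(0) cube complex of dimension at most $|S|$ whose $1$-skeleton is the Cayley graph of $W$. The Tits representation of $W$ on $\Z^S$ is faithful. It is given by $s(v)=v-2B(e_s,v)e_s$, where the matrix of $B$ has entries in $\{0,\pm1\}$. Hyperplanes correspond bijectively and equivariantly to pairs of opposite roots, and the edge from $w$ to $ws$ corresponds to $\pm we_s$.

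Take $o=1$. Each generator multiplies the $\ell^1$ norm by at most $3$. So the roots of members of $\W_\ell$ have norm at most $3^\ell$, and distinct such roots are incongruent modulo $q=3^{\ell+1}$. Let $\Gamma_\ell$ be the kernel of $\Gamma\to\mathrm{GL}_{|S|}(\Z/q)$. It is $\ell$-separating and has index at most $q^{|S|^2}$. The last assertion follows from faithfulness.
\end{proof}

\section{Lower bounds for the exceptional spectrum}\label{sec:lower}

\subsection{Hypersurfaces with many lifts}

The following elementary statement is a form of the phenomenon found in \cite{BLS}.

\begin{prop}\label{prop:barrier}
Let $X=\Gamma\backslash\HH^d$ be closed, with $d\ge3$. Let $H\le\Gamma$ be the stabilizer of a hyperplane of $\HH^d$, and suppose that it acts cocompactly on that hyperplane. For each $\eps>0$ there is $c>0$ such that every finite cover $\Gamma'\backslash\HH^d$ has at least $c\,|\Gamma'\backslash\Gamma/H|$ eigenvalues in $[0,d-2+\eps]$.
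\end{prop}

\begin{proof}
The critical exponent of $H$ is $\delta=d-2\ge\frac{d-1}2$. So the bottom of the spectrum of $H\backslash\HH^d$ is $\delta(d-1-\delta)=d-2$ \cite{Sullivan}. Choose a real function $\psi\in C_c^\infty(H\backslash\HH^d)$ with Rayleigh quotient at most $d-2+\frac\eps2$. For each double coset $\omega$ define a Lipschitz function on $\Gamma'\backslash\HH^d$ by
\[
u_\omega(x)=\Big(\sum_{gH\subset\omega}\psi(g^{-1}x)^2\Big)^{1/2}.
\]
We have $|\nabla u_\omega(x)|^2\le\sum_{gH\subset\omega}|\nabla\psi(g^{-1}x)|^2$. Unfolding shows that the Rayleigh quotient of $u_\omega$ is at most that of $\psi$. Normalize $u_\omega$ in $L^2$, and let $\Pi$ be the spectral projection onto $[0,d-2+\eps]$. Then
\[
\|\Pi u_\omega\|_2^2\ge\frac{\eps}{2(d-2+\eps)} .
\]

At most $B$ of the functions $u_\omega$ are non-zero at any point, where $B$ does not depend on $\Gamma'$. By the Cauchy--Schwarz inequality, $\sum_\omega|\langle f,u_\omega\rangle|^2\le B$ for every unit vector $f$. Summing over an orthonormal basis of the range of $\Pi$ gives $\sum_\omega\|\Pi u_\omega\|_2^2\le B\operatorname{rank}\Pi$, and the result follows.
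\end{proof}

\begin{rem}\label{rem:congruence}
In the setting of Theorem \ref{thm:main}, Lemma \ref{lem:few} gives $(|\W_\ell|+1)^D\ge|B_\ell|$, which grows exponentially in $\ell$. So for large $N$ the group $\Gamma(\fa)$ has at least $N^c$ orbits of hyperplanes. For $d\ge3$ it follows that $X_\fa$ has at least $N^{c}$ eigenvalues in $[0,d-2+\eps]$. Thus for $d\ge4$, the same hypersurfaces give $X_\fa$ many small eigenvalues and give its random double cover an almost optimal relative gap.
\end{rem}

\subsection{Proof of Theorem \ref{thm:sharp}}

Write $\Gamma=G_1\times G_2\times G_3$, and let $z_i$ be the average of the two free generators of $G_i$ and their inverses. Then $\|\lambda_\Gamma(z_i)\|=\frac{\sqrt3}{2}$. Take $\mathcal Z=\{z_1,z_2,z_3\}$ and $\eps=0.9-\frac{\sqrt3}2$. Suppose that the invariant subspace has codimension $k$. Then each $z_i$ has at most $k$ eigenvalues above $0.9$ on $\C^n$. In particular, each $G_i$ has at most $k$ orbits. As $G_i$ is normal in $\Gamma$, these orbits have equal size, at least $n/k$.

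Fix a point $x$ and let $O=G_1x$. The centralizer $A$ of $G_1$ in $\mathrm{Sym}(O)$ acts freely on $O$, so $|A|\le n$. For $i=2,3$ let $G_i'$ be the stabilizer of the set $O$ in $G_i$, and let $S_i$ be its image in $A$. Then $[G_i:G_i']\le k$, and so
\[
|S_i|=|G_i'x|\ge n/k^2 .
\]
The groups $S_2$ and $S_3$ commute. Hence $Z=S_2\cap S_3$ is abelian, and
\[
[S_2:Z]=\frac{|S_2S_3|}{|S_3|}\le k^2,\qquad|Z|\ge\frac n{k^4}.
\]
Let $L$ be the preimage of $Z$ in $G_2'$. It has index at most $k^3$ in $G_2$. The stabilizer of $x$ in $G_2$ is the kernel of $G_2'\to S_2$. Therefore, as representations of $G_2$,
\[
\ell^2(G_2x)=\bigoplus_{\psi\in\widehat Z}\Ind_L^{G_2}\psi .
\]

A spanning tree of the Schreier graph of $G_2/L$ gives a free basis of $L$ with at most $k^3+1$ elements. Divide the unit circle into $20$ equal arcs, and apply the pigeonhole principle to the values of the characters on this basis. Taking quotients, we find at least $|Z|\,20^{-(k^3+1)}$ characters $\psi$ with $|\arg\psi|\le\frac\pi{10}$ on every basis element.

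For such $\psi$, the operator $\Ind_L^{G_2}\psi(z_2)$ is the normalized adjacency matrix of the Schreier graph, with weight $1$ on the edges of the tree and with unit weights of argument at most $\frac\pi{10}$ in absolute value on the other edges. Testing on the constant vector shows that it has an eigenvalue at least $\cos\frac\pi{10}>0.9$. So there are at most $k$ such characters. We conclude that $n\le k^5\,20^{k^3+1}$. \qed

\section{Proof of Theorem \ref{thm:moment}}\label{sec:moment}

\subsection{Setup}

Call the $\Gamma'$-orbit of a hyperplane its \emph{color}. Since $\Gamma'$ is normal, the relation of having the same color is preserved by $\Gamma$. For each color $\mathfrak c$, the map
\[
g\longmapsto(-1)^{|\W(o,go)\cap\mathfrak c|}
\]
is a homomorphism $\Gamma'\to\{\pm1\}$. Indeed, $\W(o,gg'o)$ is the symmetric difference of $\W(o,go)$ and $g\W(o,g'o)$, and $g$ preserves $\mathfrak c$. Hence
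\begin{equation}\label{eq:even}
|\W(o,go)\cap\mathfrak c|\ \text{ is even for all $g\in\Gamma''$ and all colors $\mathfrak c$.}
\end{equation}

Let $\Omega$ be the finite set of tuples $(\gamma_1,\dots,\gamma_m)\in B_\ell^m$ such that $\gamma_1\cdots\gamma_m\in\Gamma''$ and $f_i(\gamma_i)>0$ for all $i$. Put
\[
R=(m\ell+1)^D .
\]

\subsection{Part I: Splitting each step}

\begin{prop}\label{prop:encode}
There are sets of vertices $A_i(\gamma_1,\dots,\gamma_{i-1})$ and $A_i'(\gamma_{i+1},\dots,\gamma_m)$, each of size at most $R$ and depending only on the indicated variables, with the following property. For every $(\gamma_1,\dots,\gamma_m)\in\Omega$ and every $i$ there is a vertex $a_i\in I(o,\gamma_io)$ such that
\[
a_i\in A_i(\gamma_1,\dots,\gamma_{i-1})\qquad\text{and}\qquad\gamma_i^{-1}a_i\in A_i'(\gamma_{i+1},\dots,\gamma_m).
\]
\end{prop}

\begin{proof}
For any tuple in $B_\ell^m$, write $g_0=1$, $g_i=\gamma_1\cdots\gamma_i$, and
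\[
\mathcal V_i=\W(g_{i-1}o,g_io).
\]
This set has at most $\ell$ elements. Both $g_{i-1}^{-1}\mathcal V_i=\W(o,\gamma_io)$ and $g_i^{-1}\mathcal V_i=\W(o,\gamma_i^{-1}o)$ are contained in $\W_\ell$.

Let $\mathcal S_i$ be the set of members of $\W_\ell$ that share a color with a member of $g_{i-1}^{-1}\mathcal V_j$ for some $j<i$. It depends only on $\gamma_1,\dots,\gamma_{i-1}$. Let $\mathcal S_i'$ be the set of members of $\W_\ell$ that share a color with a member of $g_i^{-1}\mathcal V_j$ for some $j>i$. It depends only on $\gamma_{i+1},\dots,\gamma_m$. Since $\Gamma'$ is $\ell$-separating, $\W_\ell$ contains at most one hyperplane of each color. So $|\mathcal S_i|,|\mathcal S_i'|\le m\ell$. Define
\[
A_i=\{a:M(o,a)\subset\mathcal S_i\},\qquad A_i'=\{b:M(o,b)\subset\mathcal S_i'\}.
\]
By Lemma \ref{lem:few}, both sets have size at most $R$.

Now let the tuple belong to $\Omega$. The symmetric difference of $\mathcal V_1,\dots,\mathcal V_m$ is $\W(o,g_mo)$. By \eqref{eq:even}, $\sum_j|\mathcal V_j\cap\mathfrak c|$ is even for every color $\mathfrak c$. Each term of this sum is at most $1$, because $\mathcal V_j$ is a translate of a subset of $\W_\ell$. So every color that occurs in $\mathcal V_i$ also occurs in some $\mathcal V_j$ with $j\ne i$. In other words,
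\[
\mathcal V_i=\mathcal P_i\cup\mathcal F_i,
\]
where $\mathcal P_i$ consists of the hyperplanes whose color occurs at an earlier step, and $\mathcal F_i$ of those whose color occurs at a later step. By construction, $g_{i-1}^{-1}\mathcal P_i\subset\mathcal S_i$ and $g_i^{-1}\mathcal F_i\subset\mathcal S_i'$.

Lemma \ref{lem:split} gives $v\in I(g_{i-1}o,g_io)$ with $M(g_{i-1}o,v)\subset\mathcal P_i$ and $M(g_io,v)\subset\mathcal F_i$. Put $a_i=g_{i-1}^{-1}v$. Then $a_i\in I(o,\gamma_io)\cap A_i$, and $\gamma_i^{-1}a_i=g_i^{-1}v\in A_i'$.
\end{proof}

\subsection{Part II: Summing forwards and backwards}

For a vertex $a$ define
\[
w_i(a)=\sum_{\gamma\in B_\ell:\ a\in I(o,\gamma o)}f_i(\gamma)^2 .
\]
By the bound on intervals in Lemma \ref{lem:few},
\begin{equation}\label{eq:mass}
\sum_aw_i(a)=\sum_\gamma|I(o,\gamma o)|\,f_i(\gamma)^2\le R\,\|f_i\|_2^2 .
\end{equation}
For each tuple in $\Omega$, fix vertices $a_1,\dots,a_m$ as in Proposition \ref{prop:encode}. Then $w_i(a_i)\ge f_i(\gamma_i)^2>0$. The Cauchy--Schwarz inequality gives
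\begin{equation}\label{eq:CS}
\sum_\Omega\prod_{i=1}^mf_i(\gamma_i)\le\Sigma_1^{1/2}\,\Sigma_2^{1/2},\qquad
\Sigma_1=\sum_\Omega\prod_{i=1}^m\frac{f_i(\gamma_i)^2}{w_i(a_i)},\qquad
\Sigma_2=\sum_\Omega\prod_{i=1}^mw_i(a_i).
\end{equation}

\noindent\textbf{Bound for $\Sigma_1$.} Enlarge the sum to all sequences $(a_1,\gamma_1,\dots,a_m,\gamma_m)$ such that
\[
a_i\in A_i(\gamma_1,\dots,\gamma_{i-1}),\qquad a_i\in I(o,\gamma_io),\qquad f_i(\gamma_i)>0 .
\]
Fix the variables with index less than $i$. There are at most $R$ choices of $a_i$. For each of them, the sum of $f_i(\gamma_i)^2/w_i(a_i)$ over the allowed $\gamma_i$ is at most $1$, by the definition of $w_i$. Summing out the variables in the order $i=m,m-1,\dots,1$ gives
\[
\Sigma_1\le R^m .
\]

\noindent\textbf{Bound for $\Sigma_2$.} Write $a_i=\gamma_ib_i$. Enlarge the sum to all sequences $(\gamma_1,b_1,\dots,\gamma_m,b_m)$ with $\gamma_i\in B_\ell$ and $b_i\in A_i'(\gamma_{i+1},\dots,\gamma_m)$. Fix the variables with index greater than $i$. There are at most $R$ choices of $b_i$. For each of them the map $\gamma_i\mapsto\gamma_ib_i$ is injective, because $\Gamma$ acts freely on vertices. So $\sum_{\gamma_i}w_i(\gamma_ib_i)\le R\|f_i\|_2^2$ by \eqref{eq:mass}. Summing out the variables in the order $i=1,2,\dots,m$ gives
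\[
\Sigma_2\le R^{2m}\prod_{i=1}^m\|f_i\|_2^2 .
\]

Inserting these two bounds in \eqref{eq:CS}, we obtain
\[
\sum_\Omega\prod_{i=1}^mf_i(\gamma_i)\le R^{3m/2}\prod_{i=1}^m\|f_i\|_2\le(m\ell+1)^{2Dm}\prod_{i=1}^m\|f_i\|_2 ,
\]
which proves Theorem \ref{thm:moment}. \qed

\end{document}
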